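# The unsteady triple-deck limit of the Navier–Stokes equations for data analytic in a thin strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the unsteady triple-deck system from the unforced two-dimensional Navier–Stokes equations with the no-slip condition, near a concave boundary layer such as the Blasius profile. The disturbance has the critical size $\nu^{1/8}$, so the viscous sublayer is fully nonlinear and may contain backflow. On a time interval of order $\nu^{1/4}$, the error in each of the three decks is smaller than the leading disturbance by a factor $\nu^{1/8}$. The initial vorticity needs to be analytic only within a distance $O(\nu^{3/8})$ of the wall.

## 1. Introduction

We study the Navier–Stokes system
$$\partial_{t^*}\mathbf u+\mathbf u\cdot\nabla^*\mathbf u+\nabla^*P=\nu\Delta^*\mathbf u,\qquad \nabla^*\cdot\mathbf u=0,\qquad \mathbf u|_{y^*=0}=0\tag{1.1}$$
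in $\{y^*>0\}$. The flows are $2\pi\nu^{3/8}$-periodic in $x^*$ and close to a boundary layer $(U(y^*/\sqrt\nu),0)$ with $U(0)=0$ and $U'(0)=U(\infty)=1$. Set
$$\varepsilon=\nu^{1/8},\qquad t=\frac{t^*}{\varepsilon^2},\qquad x=\frac{x^*}{\varepsilon^3},\qquad Z=\frac{y^*}{\varepsilon^5},\qquad Y=\frac{y^*}{\varepsilon^4},\qquad z=\frac{y^*}{\varepsilon^3}.\tag{1.2}$$

The theory of Stewartson [22], Neiland [18] and Messiter [17] predicts that a disturbance on these scales forms three layers. In the lower deck $Z\sim1$ the velocity is $(\varepsilon u,\varepsilon^3v)$. In the main deck $Y\sim1$ the profile $U$ is displaced by $\varepsilon A(t,x)$. In the upper deck $z\sim1$ the displacement induces a potential flow, whose pressure acts back on the lower deck. The resulting *unsteady triple-deck system* is
$$\begin{gathered}u_t+uu_x+vu_Z=-p_x+u_{ZZ},\qquad u_x+v_Z=0,\qquad u=v=0\ \text{ at }Z=0,\\ u-Z\to A\ \text{ as }Z\to\infty,\qquad p=|\partial_x|A.\end{gathered}\tag{1.3}$$
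It is the standard model for viscous–inviscid interaction and for nonlinear Tollmien–Schlichting waves [21]. A basic question is whether solutions of (1.1) actually follow it. To our knowledge, all derivations of the time-dependent system have been formal; see [14, Appendix A].

Two groups of results bear on this question. The first concerns the model itself. Iyer and Vicol [14] proved local well-posedness for tangentially analytic data. Dietert and Gérard-Varet [5] showed that analyticity cannot be relaxed in general, and Gérard-Varet, Iyer and Maekawa [7] obtained linear Gevrey well-posedness under concavity. The steady model is studied in [6, 13].

The second group concerns (1.1). The Prandtl expansion is valid for analytic data [20], and for vorticity supported away from the wall [16]. Kukavica, Vicol and Wang [15], building on [19], proved the inviscid limit for data analytic only near the wall. In the regime (1.2) the analyticity radius is $\nu^{3/8}$ and the velocity is of order one. The natural lifespan of these analytic methods is then $\nu^{3/8}$, whereas (1.3) evolves on the longer time $\nu^{1/4}$. Gérard-Varet, Maekawa and Masmoudi [8, 9] proved Gevrey stability of concave layers, for perturbations much smaller than $\nu^{1/8}$. Tollmien–Schlichting eigenmodes are constructed in [4, 11], and their nonlinear growth is studied in [3, 12]. In our units, $\nu^{1/8}$ is the amplitude at which Bian and Grenier [3] expect that growth to saturate. None of these works identifies the dynamics at that amplitude.

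Our purpose is to justify (1.3), without smallness or monotonicity assumptions in the lower deck (Theorem 3.1). We take from [15] the idea of an analyticity radius which decreases in time and vanishes at a finite distance from the wall. The decay of the Biot–Savart kernel compensates for the variation of the radius, and an energy estimate controls the region where the radius is zero. Here this distance is the height of the upper deck, which allows order-one Sobolev vorticity in the free stream.

Three more ingredients are needed to reach the time $\nu^{1/4}$.

- We straighten the displaced streamlines by a form of Prandtl's transposition, continued harmonically into the upper deck. This lowers the normal transport to a size that viscosity controls.
- We measure the main-deck error with the Rayleigh–Arnold weight $1/|U''|$ [2], which makes the largest terms skew-symmetric.
- We split off a lower-deck error and a Stokes layer, whose stream functions are smaller by a factor $\varepsilon$.

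Regularized weights of this type, and the correction of an artificial vorticity boundary condition by a boundary layer, come from [7, 9, 10]. The formula for the Stokes layer uses Ukai's factorization [23]. The nonlinear terms are exactly critical in $\varepsilon$, and we close the estimates without higher-order correctors.

Section 2 introduces the norms. Section 3 states the theorems and four main lemmas, and deduces Theorem 3.1 from them. The lemmas are proved in Sections 4–7. The appendix constructs the solutions of (1.3) to which the theorem applies.

## 2. Functional setting

### 2.1. Notation

- $f_\xi$, $\xi\in\mathbb Z$, are the Fourier coefficients in $x$. We set $\langle\xi\rangle=1+|\xi|$ and $\alpha=\varepsilon|\xi|$.
- The variable $y\ge0$ is a shifted version of $Y$, defined in (3.1). We write $\zeta=y/\varepsilon$, $\nabla=(\varepsilon\partial_x,\partial_y)$, $\nabla^\perp=(\partial_y,-\varepsilon\partial_x)$ and $\Delta=\nabla\cdot\nabla$.
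- $\kappa$ is smooth and nonincreasing, with $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$. We put $\kappa_1=\kappa(\varepsilon y)$ and $\kappa_2=\kappa(y/\sqrt\varepsilon)$.
- $\|\cdot\|$ is the norm of $\ell^2_\xi L^2_y$, and $\|f\|_{2,r}^2=\int_0^T\sum_\xi\|f_\xi\|_{L^r_y}^2\,dt$.
- $\gamma$ is a large constant, $T=\min\{T_0,\sigma/(2\gamma)\}$, and $\varepsilon\le1/\gamma$ is small. Implicit constants depend on $U$ and on $\sigma,\ell,M_0$ below, but not on $\gamma$ or $\varepsilon$.

### 2.2. Admissible flows

In addition to $U(0)=0$ and $U'(0)=U(\infty)=1$, we assume
$$U''=-\mu^2,\qquad \mu\in C^\infty([0,\infty);\mathbb R),\qquad\mu(0)=0,\qquad|\mu^{(k)}(y)|\le C_ke^{-y}.\tag{2.1}$$
The Blasius profile $U=f'$ satisfies (2.1). Indeed, $U''$ is a negative multiple of $ff''$, the function $f/y^2$ is smooth and positive, and $f''>0$ has Gaussian decay.

For a solution of (1.3) put $q=u-Z-A$ and $W=q_Z$, so that $A=\int_0^\infty W\,dZ$. Let $\sigma\in(0,1]$, $\ell\ge1$ and $\varpi(Z)=\ell Z/(\ell+Z)$. A real solution with $W\in C([0,T_0];L^2)$ is *admissible* if, for all $k\ge0$,
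$$\sum_\xi e^{2\sigma|\xi|}\sup_t\|e^{3Z}\varpi^k\partial_Z^kW_\xi\|_{L^2_Z}\le M_010^kk!,\qquad\sum_\xi e^{2\sigma|\xi|}\sup_t|A_\xi|\le\delta\ell.\tag{2.2}$$
The constant $\delta=\delta(\sigma)\le1/40$ is fixed in Section 5. The second condition is not a smallness assumption on $A$, because $\ell$ may be large.

### 2.3. Norms

Fix a smooth nonincreasing $\theta$ with $\theta=1$ on $[0,2]$, $\theta=0$ on $[12,\infty)$ and $|\theta'|\le1/8$. Define
$$E=\langle\xi\rangle^5e^{(\sigma-\gamma t)\theta(\varepsilon y)|\xi|},\qquad\Lambda=\gamma^{1/2}\bigl(1+\theta(\varepsilon y)|\xi|\bigr)^{1/2}+\varepsilon^2|\xi|,$$
and let $E_0,\Lambda_0$ be their values at $y=0$. The multiplier $\Lambda$ records the gains from the decreasing radius and from horizontal viscosity. The main-deck and lower-deck weights are
$$\varrho_M=m^{-1/2},\qquad m=\mu^2+m_0^2,\qquad m_0=\varepsilon e^{-y}+\varepsilon^{3/2}(1+\varepsilon y)^{-2},\qquad\varrho_L=\varepsilon^{1/2}e^{\zeta}.$$

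**Remark 2.1.** With $\varrho$ denoting either weight, the following hold.

(a) $E$ and $\Lambda$ are nonincreasing in $y$ and constant for $\varepsilon y\le2$. Both $E(y)/E(y')$ and $(E\Lambda)(y)/(E\Lambda)(y')$ are at most $Ce^{\alpha|y-y'|/4}$, with $C$ absolute.

(b) $\gamma^{1/2}\le\Lambda\le\Lambda_0\lesssim(1+y)^2\Lambda$, $\ \langle\xi\rangle\le\gamma^{-1}\Lambda_0^2$, and $\varepsilon|\xi|\le\gamma^{-1/2}\Lambda_0^{3/2}$.

(c) $|\varepsilon\partial_y\log E|\le\varepsilon^2|\xi|/8$ and $|\varepsilon\partial_y\log\varrho|\lesssim1$.

(d) $\|(1+y)/\varrho\|_{L^2}\lesssim1$ and $\|m_0\|_{L^2}+\|(1-\kappa_1)/\varrho_M\|_{L^2}+\|y/\varrho_L\|_{L^2}\lesssim\varepsilon$.

(e) $\varrho_M|\mu|\le1$ and $\varrho_M\le\varepsilon^{-1}e^y$. For $y\ge\sqrt\varepsilon$ we have $\varrho_M\lesssim\varepsilon^2\varrho_L$.

For (b) in the region $\varepsilon y\ge2$, use $\gamma^{1/2}|\xi|^{1/2}\le\gamma^{1/4}\varepsilon^{-1}\Lambda$. For (c), use $|m'|/m\lesssim1+|\mu'|/m_0$. The rest is direct.

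We use the analytic–Sobolev norms
$$[f]_r=\|E\Lambda f\|_{2,r}+\sum_\xi\langle\xi\rangle^{-2}\sup_t\|Ef_\xi\|_{L^r_y},\qquad|f|_r=\sum_\xi\langle\xi\rangle^{-5}\sup_t\|Ef_\xi\|_{L^r_y}.$$
Note that $\|Ef\|_{2,r}\le\gamma^{-1/2}[f]_r$ and $|f|_r+|f_x|_r\lesssim[f]_r$. If $1/r=1/r_1+1/r_2$, Young's inequality in $\xi$ gives
$$[fg]_r\lesssim[f]_{r_1}[g]_{r_2},\qquad\|Efg\|_{2,r}\lesssim\|Ef\|_{2,r_1}|g|_{r_2}+|f|_{r_1}\|Eg\|_{2,r_2}.\tag{2.3}$$

For functions vanishing at $y=0$, the energy norms are
$$\|w\|_{X(\varrho)}=\sup_t\|\varrho Ew\|+\|\varrho E\Lambda w\|_{2,2}+\|\varrho E\varepsilon w_y\|_{2,2},\qquad\|w\|_{X'}=\sup_t\|\varrho_M\langle\xi\rangle^{-3}E\varepsilon w_y\|.$$
Thus $[\varrho w]_2\lesssim\|w\|_{X(\varrho)}$. For source terms, $\|f\|_{X^*(\varrho)}$ is the best constant in
$$\Bigl|\int_0^T\langle\varrho Ef,\Xi\rangle\,dt\Bigr|\le C\bigl(\|\Lambda\Xi\|_{2,2}+\|\varepsilon\Xi_y\|_{2,2}\bigr),\qquad\Xi|_{y=0}=0,$$
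and $\|f\|_{F'}=\|\varrho_M\langle\xi\rangle^{-3}Ef\|_{2,2}$. The total norm of a pair is
$$\|(w_M,w_L)\|_{\mathcal X}=\|w_M\|_{X(\varrho_M)}+\|w_M\|_{X'}+\|w_L\|_{X(\varrho_L)}.$$

For known coefficients, $f=O(k(y))$ means that $\sum_\xi\langle\xi\rangle^je^{\sigma|\xi|}\sup_{t,y}|f_\xi/k|\le C_j$ for every $j$. We write $O_2(k)$ if the supremum in $y$ is replaced by the $L^2(d\zeta)$ norm. These classes are stable under $\partial_x$ and under multiplication by $O(1)$ functions.

## 3. Main results

Given an admissible solution, write $f^\sharp=e^{-\varepsilon y|\partial_x|}f$ and $\chi=1-\kappa(\zeta/\ell)$. Define $y$ by
$$Y=h(t,x,y)=y-\varepsilon a,\qquad a=\chi A^\sharp,\qquad J=h_y=1-\chi'(\zeta)A^\sharp+\varepsilon^2\chi p^\sharp.\tag{3.1}$$
For small $\delta$ and $\varepsilon$ this is a diffeomorphism of the half-line. We prescribe the initial vorticity
$$(\partial_{y^*}u_1-\partial_{x^*}u_2)|_{t=0}=\nu^{-1/2}\bigl(U'(y)+W(0,x,Z)+\varepsilon^2w_0(x,y)\bigr),\tag{3.2}$$
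where $w_0$ is any real function, possibly depending on $\nu$, such that
$$w_0|_{y=0}=0,\qquad\|\varrho_ME(0)w_0\|+\|\varrho_ME(0)\varepsilon\partial_yw_0\|\le M_0.\tag{3.3}$$
The initial velocity is the divergence-free field with this vorticity that is tangent to the wall and differs from $U(Y)e_1$ by an $L^2$ field. Let $U^\nu$ be the Dirichlet heat evolution of $U(y^*/\sqrt\nu)$. By *the* solution of (1.1) we mean the unique one with $\mathbf u-U^\nu e_1\in L^\infty_tL^2\cap L^2_tH^1_0$ locally in time.

**Theorem 3.1.** *Assume (2.1), and let $(u,v,A)$ be an admissible solution of (1.3). There are $T,\nu_0,C>0$ such that, for $\nu\le\nu_0$ and every $w_0$ obeying (3.3), the solution $\mathbf u=(u_1,u_2)$ of (1.1), (3.2) satisfies*
$$\bigl|u_1-U(Y)-\varepsilon AU'(Y)-\varepsilon q(t,x,Z)\bigr|\le C\varepsilon^2,\qquad\bigl|u_2+\varepsilon^2U(Y)e^{-z|\partial_x|}A_x\bigr|\le C\varepsilon^3\tag{3.4}$$
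*everywhere, for $0\le t^*\le T\nu^{1/4}$. On the same interval, for each $R\ge1$,*
$$|u_1-\varepsilon u|\le C_R\varepsilon^2,\qquad|u_2-\varepsilon^3v|\le C_R\varepsilon^4\qquad\text{for }Z\le R,\tag{3.5}$$
$$\bigl|u_1-1+\varepsilon^2e^{-z|\partial_x|}p\bigr|\le C_R\varepsilon^3\qquad\text{for }z\ge1/R.\tag{3.6}$$

Admissible solutions exist for data of any size.

**Theorem 3.2.** *Let $W_0$ be real, and let $A_0=\int_0^\infty W_0\,dZ$. Assume*
$$\sup_k\frac1{8^kk!}\sum_\xi e^{4\sigma|\xi|}\|e^{2Z^2}\varpi^k\partial_Z^kW_{0,\xi}\|_{L^2}<\infty,\qquad\sum_\xi e^{2\sigma|\xi|}|A_{0,\xi}|\le\frac{\delta\ell}2.$$
*Then (1.3) has an admissible solution with $W|_{t=0}=W_0$, for some $T_0,M_0>0$.*

Theorem 3.1 is proved in Sections 3.4 and 3.5, and Theorem 3.2 in the appendix.

**Remark 3.3.** Every finite sum of terms $F(x)Z^ke^{-3Z^2}$, with $F$ real analytic, is allowed in Theorem 3.2, with $\sigma$ small and $\ell$ large. The lower deck may therefore contain inflection points and backflow. For $\varepsilon y\ge12$, condition (3.3) involves only finitely many derivatives. In particular one may take $w_0=\varepsilon^2F(x,\varepsilon y)$, with $F\in H^6$ compactly supported in $\{\varepsilon y>12\}$. This is free-stream vorticity of order one in the original units.

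**Remark 3.4.** The result is local in the triple-deck time $t$, and it treats a flat wall and periodic disturbances. Assumption (2.1) forces $U'''(0)=0$, as for the Blasius layer. We make no claim for other concave profiles.

### 3.1. Vorticity formulation

Write $\mathbf u=(\psi_Y,-\varepsilon\psi_x)$ and $\omega=\varepsilon^2\psi_{xx}+\psi_{YY}$. The vorticity equation is
$$\varepsilon\omega_t+\psi_Y\omega_x-\psi_x\omega_Y=\varepsilon^3(\varepsilon^2\omega_{xx}+\omega_{YY}).$$
Let $\Phi,\Omega$ denote $\psi,\omega$ as functions of $(t,x,y)$. Then
$$\varepsilon J\Omega_t+\Phi_y\Omega_x-(\Phi_x+\varepsilon h_t)\Omega_y=\varepsilon^3\Delta_G\Omega,\qquad\Delta_G\Phi=J\Omega,\tag{3.7}$$
with $\Phi=\Phi_y=0$ at $y=0$, where
$$\Delta_G=\nabla\cdot G\nabla,\qquad G=\begin{pmatrix}J&\varepsilon^2a_x\\ \varepsilon^2a_x&(1+\varepsilon^4a_x^2)/J\end{pmatrix}.$$

### 3.2. Representation of the solution

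Put $Q=-\int_Z^\infty q$ and $B=-\frac12A^2-Q|_{Z=0}$. The lower-deck stream function is $\Psi=\frac12(Z+A)^2+B+Q$. Letting $Z\to\infty$ in (1.3) gives
$$B_x=A_t+p_x.\tag{3.8}$$
For a function $F(t,x,Z)$, write $\widetilde F=F(t,x,\zeta-a)$. Define
$$g(y)=U(y)\Bigl(\frac1y+\int_0^y\bigl(1+s^{-2}-U(s)^{-2}\bigr)ds\Bigr),\qquad n=\frac{gU''}U.$$
Since $U=y+O(y^4)$, the function $g$ is smooth and bounded, and
$$g(0)=1,\qquad g'(0)=0,\qquad Ug'-U'g=U^2-1,\qquad g''=2U'+n.\tag{3.9}$$
Also $|n|\lesssim|\mu|e^{-y}$, and $g',n',n''$ are $O(e^{-2y})$. The approximate solution is
$$\Phi^a=\int_0^yU+\varepsilon^2(\Phi_1+\Phi_2),\qquad\Omega^a=U'(y)+\varepsilon^2pn+\widetilde W,$$
$$\Phi_1=\widetilde Q+\zeta(1-\chi)A+\tfrac12(1-\chi)^2A^2,\qquad\Phi_2=\kappa_1\bigl(B+p(g-1)\bigr).$$
With $V=\Phi_{1,x}+\Phi_{2,x}-a_t$ and
$$\mathcal R[F]=\varepsilon^{-2}JF_t+\varepsilon^{-3}\Phi^a_yF_x-\varepsilon^{-1}VF_y-\Delta_GF,$$
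its residuals are
$$R_M=\mathcal R[U'+\varepsilon^2pn],\qquad R_L=\mathcal R[\widetilde W],\qquad R_0=\varepsilon^{-2}(J\Omega^a-\Delta_G\Phi^a).$$

We seek $\Phi=\Phi^a+\varepsilon^2\phi$ and $\Omega=\Omega^a+\varepsilon^2w/J$. Then (3.7) becomes
$$\mathcal Lw+\varepsilon^{-1}(\Omega^a_x\phi_y-\Omega^a_y\phi_x)+\mathcal N(\phi,w)=-R_M-R_L,\qquad\Delta_G\phi=w+R_0.\tag{3.10}$$
Here $\mathcal N(\phi,w)=\nabla\cdot(J^{-1}w\nabla^\perp\phi)$ and
$$\mathcal Lw=w_t+\varepsilon^{-1}Uw_x+(cw)_x-\varepsilon\nabla\cdot(K\varepsilon\nabla w+dw),$$
$$K=G/J,\qquad c=\varepsilon^{-1}(\Phi^a_y/J-U),\qquad d=\varepsilon G\nabla J^{-1}+(0,V/J).$$

We split $w=w_M+w_L+w_S$. The first two parts vanish at the wall. The third is the Stokes layer generated by a boundary datum $b(t,x)$:
$$S_t=\varepsilon^2\Delta S,\qquad S|_{y=0}=b,\qquad S|_{t=0}=0,\qquad w_{S,\xi}=(\partial_y-\alpha)S_\xi.$$
With $\Delta^{-1}$ the Dirichlet inverse, set
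$$\phi^M=\Delta^{-1}(\kappa_1w_M),\qquad\mathcal Aw_M=\varepsilon^{-1}m\kappa_1\phi^M_x.$$
Since $U''=-\mu^2$, the first equation in (3.10) follows from
$$(\mathcal L+\mathcal A)w_M=f_M,\qquad\mathcal Lw_L=f_L,\tag{3.11}$$
where
$$\begin{aligned}f_M&=-R_M+(\mathcal Aw_M-\varepsilon^{-1}\mu^2\phi_x)-\varepsilon(p_xn\phi_y-pn'\phi_x)-\mathcal N\bigl(\phi,w_M+(1-\kappa_2)w_L\bigr),\\ f_L&=-R_L-\varepsilon^{-1}(\widetilde W_x\phi_y-\widetilde W_y\phi_x)-\mathcal Lw_S-\mathcal N(\phi,\kappa_2w_L+w_S).\end{aligned}$$
The initial data are $w_M=J(w_0-pn)$ and $w_L=0$, in agreement with (3.2).

### 3.3. Main estimates

**Lemma 3.5 (Approximate solution).** *We have $\Phi^a=\Phi^a_y=0$ at $y=0$, and the following hold.*

(a) *$G=K=I$ and $J=1$ for $\zeta\le\ell$. Each of $G-I$, $K-I$, $J-1$ is $O(\mathbf 1_{\zeta\le2\ell}+\varepsilon^2e^{-\varepsilon y})$, and*
$$\sum_\xi\langle\xi\rangle^6e^{\sigma|\xi|}\sup_{t,y}\bigl(|(G-I)_\xi|+|(K-I)_\xi|\bigr)\le C_\sigma\delta+C\varepsilon^2.$$

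(b) *$c$, $\varepsilon J_y$, $\varepsilon K_y$ and $\varepsilon d_y$ are $O(1)$. Also $d=O(\min\{\zeta,1\})$ and $\Phi^a_y=O(\varepsilon(\zeta^{1/2}+\zeta))$.*

(c) *$\widetilde W$ and $\zeta\partial_\zeta\widetilde W$ are $O_2(e^{-2\zeta})$.*

(d) *$\varrho_MR_M=O(e^{-y/2})$, $R_L=O_2(e^{-3\zeta/2})$, and $R_0=O(\mathbf 1_{\zeta\le2\ell}+\varepsilon ye^{-2y}+\varepsilon^2e^{-\varepsilon y})$.*

From now on $N=1+\|(w_M,w_L)\|_{\mathcal X}$.

**Lemma 3.6 (Stream function).** *For $(w_M,w_L)\in\mathcal X$ there are $b$ and $\phi$, depending affinely on the pair, such that $\Delta_G\phi=w_M+w_L+w_S+R_0$, $\phi|_{y=0}=0$, and $\phi_y\to0$ in $L^2_{t,x}$ as $y\to0$. They satisfy*
$$[b]_\infty+[\phi]_\infty+[(1+y)\nabla\phi]_\infty+[\phi^M]_\infty+[\nabla\phi^M]_\infty\lesssim N,\tag{3.12}$$
$$[(1+y)^{-1}(\phi-\phi^M)]_\infty\lesssim\varepsilon N,\qquad\|\mathbf 1_{y\le2\sqrt\varepsilon}\,E\phi_x\|_{2,\infty}\lesssim\gamma^{-1/2}N.\tag{3.13}$$
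*If $b^*_\xi$ is the Hardy–Littlewood maximal function in time of $\mathbf 1_{[0,T]}E_0b_\xi$, then*
$$E_0\bigl(|yw_{S,\xi}|+\zeta|y\,\varepsilon\nabla w_{S,\xi}|\bigr)\lesssim e^{-4\zeta-\Lambda_0\zeta/8}\,b^*_\xi.\tag{3.14}$$
*For the difference of two pairs, the same bounds hold with $N$ replaced by the norm of the difference.*

**Lemma 3.7 (Energy estimate).** *For given $f_M$, $f_L$ and the initial data above, the Dirichlet problems (3.11) are uniquely solvable, and*
$$\|(w_M,w_L)\|_{\mathcal X}\lesssim\|\varrho_ME(0)w_M(0)\|+\|\varrho_ME(0)\varepsilon\partial_yw_M(0)\|+\|(f_M,f_L)\|_{\mathcal F},$$
*where $\|(f_M,f_L)\|_{\mathcal F}=\|f_M\|_{X^*(\varrho_M)}+\|f_M\|_{F'}+\|f_L\|_{X^*(\varrho_L)}$.*

**Lemma 3.8 (Source terms).** *With $b,\phi$ from Lemma 3.6, we have $\|(f_M,f_L)\|_{\mathcal F}\lesssim\gamma^{-1/2}N^2$. On a ball $\{N\le N_0\}$, the map $(w_M,w_L)\mapsto(f_M,f_L)$ has Lipschitz constant at most $C\gamma^{-1/2}N_0$.*

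### 3.4. Closing the estimates

Given a real pair in $\mathcal X$, compute $b$ and $\phi$, form $f_M$ and $f_L$, and solve (3.11). The initial terms in Lemma 3.7 are bounded by a constant, by (3.3) and Remark 2.1(e). The new pair therefore has norm at most $C_0+C\gamma^{-1/2}N^2$, with $C_0$ and $C$ independent of $\gamma$ and $\varepsilon$.

Choose $\gamma$ so large that this map is a contraction of the ball of radius $2C_0$. This fixes $T$, and we then take $\varepsilon$ small. The fixed point solves (3.10) in $\{y>0\}$. By (3.12),
$$|\phi_x|+(1+y)|\phi_y|+|\phi_{xy}|\lesssim1\qquad\text{on }[0,T].\tag{3.15}$$

### 3.5. The triple-deck limit

*Proof of Theorem 3.1.* Let $\mathbf u$ be the velocity with stream function $\Phi^a+\varepsilon^2\phi$. We first show that it is the solution of (1.1). For fixed $\nu$, the field $\mathbf u-U(Y)e_1$ is bounded in $L^2\cap L^\infty$, and the vorticity equation holds in the open half-plane. The initial velocity is attained in $L^2$, because $w_M,w_L$ are continuous in time in their weighted $L^2$ spaces and $S\to0$ in $L^2$ as $t\to0$.

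Averaging the vorticity equation in $x$ shows that the defect in the averaged horizontal momentum equation is independent of $Y$. After mollification it is square integrable in $Y$, so it vanishes. Hence the weak form of (1.1) holds for all divergence-free test fields supported away from the wall.

Now consider a smooth divergence-free test field vanishing at the wall. Its stream function may be taken $O(Y^2)$. Cut this stream function off at height $\eta$. All the resulting errors tend to zero with $\eta$ by boundedness, except for a viscous term bounded by $C_\nu\eta^{-1}\iiint_{Y\le2\eta}|u_1|$. This term also tends to zero, since $\Phi^a_y$ and $\phi_y$ vanish at the wall.

Thus $\mathbf u-U^\nu e_1$ is a very weak $L^2_{t,x}$ solution of the no-slip Stokes system, with force $\nabla^*\cdot F$ and $F\in L^\infty_tL^2$. Testing with solutions of the backward Stokes system shows that such a solution is unique. It therefore equals the energy solution, and $\mathbf u$ belongs to the uniqueness class for (1.1).

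We turn to the error bounds. We have $u_1=\Phi_y/J$ and $u_2=-\varepsilon\Phi_x-\varepsilon^2a_xu_1$. For bounded $\zeta$, (4.1) below gives $\psi=\varepsilon^2\Psi+\varepsilon^2(\Theta+\phi)$, where $\Theta$ and $\Theta_\zeta$ are $O(\varepsilon^2)$. By (3.15), $|\phi_y|\lesssim1$ and $|\phi_x|\lesssim y=\varepsilon\zeta$. This proves (3.5), and also the first bound in (3.4) for $\zeta\le2\ell$.

For $\zeta\ge2\ell$ we have $y=Y+\varepsilon A^\sharp$ and
$$u_1=\frac{U(y)}{1+\varepsilon^2p^\sharp}+\varepsilon q+\frac{\varepsilon^2}J(\Phi_{2,y}+\phi_y).$$
Since $A^\sharp-A=O(\varepsilon y)$, Taylor's formula gives the first bound in (3.4). For $z\ge1/R$, both $\Phi_{2,y}$ and $\phi_y$ are bounded by $C_R\varepsilon$, while $1-U$ and $q$ are exponentially small. This gives (3.6). Finally $|\Phi_x|\lesssim\varepsilon^2$, $|u_1-U(Y)|\lesssim\varepsilon$ and $(1-\chi)U(Y)\lesssim\varepsilon$, which give the second bound in (3.4). ∎

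## 4. Estimates for the approximate solution

*Proof of Lemma 3.5.* Part (a) follows from (3.1), (2.2), the bound $|\chi'|\lesssim1/\ell$, and a Neumann series for $1/J$.

**The lower-deck profile.** Expand
$$\widetilde W=\sum_k\frac{(-a)^k}{k!}\,\partial_Z^kW(t,x,\zeta).$$
On the support of $a$ we have $\varpi\ge\ell/2$. By (2.2), the $k$th term is at most $M_0(20\delta)^k$ in the norm $\sum_\xi e^{2\sigma|\xi|}\sup_t\|e^{3\zeta}(\cdot)_\xi\|_{L^2_\zeta}$. The same argument applies to $\varpi(\zeta)\widetilde{W_Z}$ and, with a smaller radius, to $x$-derivatives of $W$. Since $\partial_\zeta\widetilde W=J\widetilde{W_Z}$, we obtain (c).

Integrating $\partial_\zeta\widetilde q=J\widetilde W$ and $\partial_\zeta\widetilde Q=J\widetilde q$ from infinity shows that $\Phi_1$ and $\Phi_{1,\zeta}$ are $O(e^{-2\zeta})$. The same argument bounds $\widetilde{Q_{xx}}$. By (3.8), $A_t$ and $p_t$ are $O(1)$.

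Write $\Phi^a=\varepsilon^2(\widetilde\Psi+\Theta)$. Explicitly,
$$\Theta=\varepsilon^{-2}\int_0^y(U(s)-s)\,ds+(\Phi_2-B)+\tfrac12\bigl((\zeta+(1-\chi)A)^2-(\zeta-a+A)^2\bigr).$$
The two quantities being squared differ by $\chi(A-A^\sharp)=O(\varepsilon^2\zeta)$. Together with (3.9), this gives
$$\Theta=\Theta_\zeta=0\ \text{ at }\zeta=0,\qquad\Theta_{\zeta\zeta}=O(\varepsilon^2(1+\zeta)^2).\tag{4.1}$$
The boundary conditions follow.

**The coefficients.** For $\zeta\le\ell$ we have $\varepsilon^{-1}\Phi^a_y=\zeta+\int_0^\zeta W+\Theta_\zeta$. In general, $\Phi^a_y=U+\varepsilon\Phi_{1,\zeta}+\varepsilon^2\Phi_{2,y}$. These identities give the bound on $\Phi^a_y$. Next,
$$c=\varepsilon^{-1}U(J^{-1}-1)+J^{-1}(\Phi_{1,\zeta}+\varepsilon\Phi_{2,y})=O(1),$$
because $U\le\varepsilon\zeta$. Finally $V$ and $V_\zeta$ are $O(1)$ and $V|_{y=0}=0$. This proves (b).

**The residual $R_L$.** The function $W$ satisfies $W_t+\Psi_ZW_x-\Psi_xW_Z=W_{ZZ}$. Hence
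$$R_L=\varepsilon^{-2}\bigl(\Theta_\zeta\widetilde W_x-\Theta_x\widetilde W_\zeta\bigr)-\varepsilon^2J\widetilde{W_{xx}}.$$
The claim follows from (4.1) and (c).

**The residual $R_M$.** Using $Un=gU''$, we compute
$$R_M=Jp_tn+(\Phi_{1,\zeta}+\varepsilon\Phi_{2,y})p_xn-\varepsilon^{-1}(V-p_xg)U''-\varepsilon Vpn'-\Delta_GU'-\varepsilon^2\Delta_G(pn).$$
By (3.8),
$$V-p_xg=\Phi_{1,x}+(1-\chi)A_t+\chi(A_t-A_t^\sharp)+(\kappa_1-1)(A_t+p_xg)=O(e^{-2\zeta}+\varepsilon y).$$
Moreover,
$$\Delta_GU'=G_{22}U'''+(\partial_yG_{22}+\varepsilon\partial_xG_{12})U'',\qquad\partial_yG_{22}=O(\varepsilon^{-1}\mathbf 1_{\zeta\le2\ell}+\varepsilon^3).$$
Remark 2.1(e) gives $\varrho_M|U''|\lesssim ye^{-y}$ and
$$\varrho_M\bigl(|U'''|+|n|+\varepsilon|n'|+\varepsilon|n''|\bigr)\lesssim e^{-y}.\tag{4.2}$$
Each term of $\varrho_MR_M$ is therefore $O(e^{-y/2})$.

**The residual $R_0$.** For $\zeta\le2\ell$, (4.1) yields
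$$\varepsilon^2R_0=J\bigl(U'-1+\varepsilon^2pn-\varepsilon^4\widetilde{\Psi_{xx}}\bigr)-\varepsilon^2\Delta_G\Theta=O(\varepsilon^2).$$
For $\zeta\ge2\ell$ we have $\Phi_1=\widetilde Q$ and $J\widetilde W-\varepsilon^2\Delta_G\widetilde Q=-\varepsilon^4J\widetilde{Q_{xx}}$. There $J=1+\varepsilon^2p^\sharp$, and the harmonicity of $A^\sharp$ gives
$$\partial_yG_{22}+\varepsilon\partial_xG_{12}=\varepsilon^3(|\partial_x|^2+\partial_x^2)A^\sharp+O(\varepsilon^5e^{-\varepsilon y})=O(\varepsilon^5e^{-\varepsilon y}).$$
Consequently
$$JU'-\Delta_G\int_0^yU=2\varepsilon^2p^\sharp U'+O(\varepsilon^4e^{-\varepsilon y}),\qquad\Delta_G\Phi_2=pg''+O(\varepsilon^2e^{-\varepsilon y}).$$
By (3.9), $R_0=2(p^\sharp-p)U'+O(\varepsilon^2e^{-\varepsilon y})$ in this region. This completes (d). ∎

## 5. Estimates for the stream function

*Proof of Lemma 3.6.*

**The Stokes layer.** We have
$$S_\xi(t)=\int_0^tk(\tau,\zeta)e^{-\varepsilon^4\xi^2\tau}b_\xi(t-\tau)\,d\tau,\qquad k=\frac{\zeta e^{-\zeta^2/4\tau}}{\sqrt{4\pi\tau^3}}.$$
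Moving $E_0$ inside the integral produces the factor $e^{-\gamma|\xi|\tau}$. Since $\gamma\tau\le1/2$, for $j\le2$ we have
$$\zeta^j|\partial_\zeta^jk|\,e^{-(\gamma|\xi|+\varepsilon^4\xi^2)\tau}\lesssim\frac{\zeta\,e^{-\zeta^2/16\tau-\Lambda_0^2\tau/2}}{(\tau+\zeta^2)^{3/2}}\le\frac{\zeta\,e^{-\Lambda_0\zeta/3}}{(\tau+\zeta^2)^{3/2}}.$$
The kernel $\zeta(\tau+\zeta^2)^{-3/2}$ decreases in $\tau$ and has integral $2$. Hence
$$E_0\,\zeta^j|\partial_\zeta^jS_\xi|\lesssim e^{-\Lambda_0\zeta/3}\,b^*_\xi.$$
For large $\gamma$ this implies (3.14), because $\varepsilon^2|\xi|\le\Lambda_0$.

Put $\phi_{S,\xi}=\int_0^ye^{-\alpha(y-y')}S_\xi\,dy'$. Then $\Delta\phi_S=w_S$ and $(\partial_y+\alpha)\phi_{S,\xi}=S_\xi$. The maximal theorem in $L^2_t$ and $L^\infty_t$ gives
$$\varepsilon^{-1}[\phi_S]_\infty+[(1+y)\nabla\phi_S]_\infty\le C[b]_\infty,\tag{5.1}$$
with $C$ absolute.

**The flat Laplacian.** The kernel $\mathcal G$ of $-\Delta^{-1}$ is $(e^{-\alpha|y-y'|}-e^{-\alpha(y+y')})/2\alpha$, or $\min\{y,y'\}$ when $\xi=0$. It satisfies
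$$0\le\mathcal G\le\min\{y,y'\}e^{-\alpha|y-y'|},\qquad(1+y)\bigl(|\mathcal G_y|+\alpha\mathcal G\bigr)\lesssim(1+y')e^{-\alpha|y-y'|/2}.$$
By Remark 2.1(a), the exponentials absorb the variation of $E$ and $E\Lambda$ in $y$. Thus
$$[\Delta^{-1}f]_\infty\lesssim[yf]_1,\qquad[y^{-1}\Delta^{-1}f]_\infty\lesssim[f]_1,\qquad[(1+y)\nabla\Delta^{-1}f]_\infty\lesssim[(1+y)f]_1.\tag{5.2}$$
Let $f=w_M+w_L+R_0$. Remark 2.1(d) and Lemma 3.5(d) give
$$[(1+y)f]_1+[(1+y)w_M]_1\lesssim N,\qquad[(1-\kappa_1)w_M]_1+[R_0]_1+[yw_L]_1\lesssim\varepsilon N.\tag{5.3}$$

**The metric and the no-slip condition.** The operator $\mathcal P=\nabla\Delta^{-1}\nabla\cdot$ is the sum of $F\mapsto(0,F_2)$ and an integral operator with kernel bounded by $C\alpha e^{-\alpha|y-y'|}$. It is therefore bounded for $[\cdot]_\infty$, with an absolute constant. We solve
$$\phi=\Delta^{-1}f+\phi_S-\Delta^{-1}\nabla\cdot F,\qquad F=(G-I)\nabla\phi,\qquad b=\bigl((\mathcal PF)_2-\partial_y\Delta^{-1}f\bigr)\big|_{y=0}.$$
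The traces are defined, since $F=0$ near the wall.

By Lemma 3.5(a), $[F]_\infty\le(C_\sigma\delta+C\varepsilon^2)[\nabla\phi]_\infty$. If $\delta=\delta(\sigma)$ and $\varepsilon$ are small, Neumann series and (5.1) determine first $\nabla\phi$ in terms of $b$, and then $b$. They give $[b]_\infty+[\nabla\phi]_\infty\lesssim N$. We also take $\delta$ so small that the sum in Lemma 3.5(a) is at most $1/8$. This fixes $\delta$.

The function $\phi_y-S$ is continuous at the wall, with value $-b$, while $S\to b$ in $L^2_{t,x}$. This is the no-slip condition.

**The refined bounds.** Lemma 3.5(a) gives $[(1+y)F]_\infty+\varepsilon^{-1}[F]_1\lesssim N$. The kernel of $\Delta^{-1}\nabla\cdot$ is bounded by $Ce^{-\alpha|y-y'|}$, and
$$(1+y)\alpha e^{-\alpha|y-y'|}\lesssim\bigl(\alpha(1+y')+1\bigr)e^{-\alpha|y-y'|/2}.$$
Hence $[\Delta^{-1}\nabla\cdot F]_\infty\lesssim\varepsilon N$ and $[(1+y)\mathcal PF]_\infty\lesssim N$. Together with (5.1)–(5.3), this proves (3.12) and the first bound in (3.13).

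For the second bound, let $y\le2\sqrt\varepsilon$ and $\xi\ne0$. There $\Lambda=\Lambda_0\ge\gamma^{1/2}|\xi|^{1/2}$. With $\phi'=\phi-\phi^M$, we have
$$|\xi\phi'_\xi|=|\xi|^{1/2}\,|\varepsilon^{-1}\phi'_\xi|^{1/2}\,|\alpha\phi'_\xi|^{1/2},\qquad|\xi\phi^M_\xi|\le|\xi|\,y\,\alpha^{-1/2}\|\kappa_1w_{M,\xi}\|_{L^2}\le2|\xi|^{1/2}\|\kappa_1w_{M,\xi}\|_{L^2}.$$
The bounds already proved now give the claim. The whole construction is affine in the pair, which gives the statement on differences. ∎

## 6. The energy estimate

*Proof of Lemma 3.7.* We derive the bounds for the Galerkin truncations in $\xi$, which are finite systems of one-dimensional linear parabolic equations. Passing to the limit gives existence. Uniqueness follows from the unweighted $L^2$ estimate at fixed $\varepsilon$.

**The $X$ norm.** Let $(w,\varrho,f)$ be $(w_M,\varrho_M,f_M)$ or $(w_L,\varrho_L,f_L)$. Put $\Xi=\varrho Ew$ and $\mathcal D=\|\varrho E\varepsilon\nabla w\|$. Pair the equation with $\varrho^2E^2w$ and take real parts. The time derivative gives
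$$\tfrac12\tfrac d{dt}\|\Xi\|^2+\gamma\|(\theta|\xi|)^{1/2}\Xi\|^2.$$

The two terms of order $\varepsilon^{-1}$ contribute nothing. This is clear for $U\partial_x$. For $\mathcal A$, we use that $\varrho_M^2m=1$, that $E=E_0$ on the support of $\kappa_1$, and that $\mathcal G$ is real and symmetric:
$$\operatorname{Re}\langle\mathcal Aw,\varrho_M^2E^2w\rangle=\varepsilon^{-1}\operatorname{Re}\sum_\xi i\xi E_0^2\,\langle\Delta^{-1}(\kappa_1w_\xi),\kappa_1w_\xi\rangle=0.$$

The term $(cw)_x$ must be estimated also where $\theta=0$. Since $c$ is real, its contribution is
$$\frac12\sum_{\xi,\eta}\int i(\xi\lambda-\eta\lambda^{-1})\,c_{\xi-\eta}\,\Xi_\eta\overline{\Xi_\xi}\,dy,\qquad\lambda=\frac{E(\xi)}{E(\eta)}.$$
With $k=\xi-\eta$, we have $\lambda^{\pm1}\le\langle k\rangle^5e^{\sigma|k|}$ and $|\log\lambda|\lesssim\langle k\rangle^2(\theta+\langle\xi\rangle^{-1})$. Therefore
$$|\xi\lambda-\eta\lambda^{-1}|\lesssim\langle k\rangle^8e^{\sigma|k|}(1+\theta|\xi|)^{1/2}(1+\theta|\eta|)^{1/2},$$
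and this term is bounded by $C\|(1+\theta|\xi|)^{1/2}\Xi\|^2$.

Multiplication by $K-I$ has norm at most $1/8$ in the weighted space. By Remark 2.1(c), the viscous term is at least
$$\tfrac78\mathcal D^2-\tfrac98\mathcal D\bigl(\tfrac14\mathcal D+C\|\Xi\|\bigr)\ge\tfrac12\mathcal D^2-C\|\Xi\|^2.$$
The term containing $d$ is bounded by $C\|\Xi\|(\mathcal D+\|\Xi\|)$. For large $\gamma$ we arrive at
$$\tfrac12\tfrac d{dt}\|\Xi\|^2+\tfrac\gamma2\|(\theta|\xi|)^{1/2}\Xi\|^2+\tfrac14\mathcal D^2\le C\|\Xi\|^2+\operatorname{Re}\langle\varrho Ef,\Xi\rangle.$$
Since $\gamma T\le1/2$, integration in time gives
$$\|w\|_{X(\varrho)}\lesssim\|\Xi(0)\|+\|f\|_{X^*(\varrho)}.$$

**The $X'$ norm.** Let $w=w_M$, $\varrho=\varrho_M$ and $E'=\langle\xi\rangle^{-3}E$. Write the equation as
$$w_t+\varepsilon^{-1}Uw_x+\mathcal Aw-\varepsilon^2K_{22}w_{yy}=f_M+f'.$$
By Lemma 3.5, $f'$ is a combination of $w,w_x,w_{xx},\varepsilon w_y,\varepsilon w_{xy}$ with $O(1)$ coefficients. Hence $\|f'\|_{F'}\lesssim\|w\|_{X(\varrho)}$.

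Pair this equation with $-\varepsilon^2\partial_y(\varrho^2E'^2w_y)$. There are no boundary terms, since $w_t$, $U$ and $\mathcal Aw$ vanish at the wall. The time derivative gives $\frac12\frac d{dt}\|\varrho E'\varepsilon w_y\|^2$ plus a nonnegative term. The viscous term controls $\frac12\|\varrho E'\varepsilon^2w_{yy}\|^2$, up to an error $C\|\varrho E\varepsilon w_y\|^2$.

After integration by parts, the two terms of order $\varepsilon^{-1}$ give
$$\operatorname{Re}\bigl\langle\varrho E'\bigl(U'w_x+\partial_y(m\kappa_1\phi^M_x)\bigr),\ \varrho E'\varepsilon w_y\bigr\rangle.$$
The function $\varrho(m+|m'|)$ is bounded in $L^2$. By the kernel bounds of Section 5, this expression is at most $C\|\varrho Ew\|\,\|\varrho E\varepsilon w_y\|$. Integrating in time,
$$\|w\|_{X'}\lesssim\|\varrho E(0)\varepsilon w_y(0)\|+\|w\|_{X(\varrho)}+\|f_M\|_{F'}.\qquad∎$$

## 7. Estimates for the source terms

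We first record three ways to bound the dual norm.

**Lemma 7.1.** *For either weight $\varrho$ and for $j\in\{0,1\}$,*
$$\|\varepsilon\nabla\cdot F\|_{X^*(\varrho)}\lesssim\|\varrho EF\|_{2,2}\le\gamma^{-1/2}[\varrho F]_2,\tag{7.1}$$
$$\|\partial_x^jF\|_{X^*(\varrho)}\lesssim\gamma^{-1}[(1+y)^4\varrho F]_2.\tag{7.2}$$
*The factor $(1+y)^4$ may be omitted if $F$ is supported in $\{\varepsilon y\le2\}$. Moreover,*
$$\|f\|_{X^*(\varrho_L)}\lesssim\|\Lambda_0^{-1/2}Ee^{2\zeta}yf\|_{2,\infty}.\tag{7.3}$$

*Proof.* For (7.1), integrate by parts and use Remark 2.1(c). For (7.2), use $\|f\|_{X^*(\varrho)}\le\|\varrho E\Lambda^{-1}f\|_{2,2}$ and Remark 2.1(b). For (7.3), split the following integral at $y=\varepsilon/\Lambda_0$, and use $|\Xi_\xi|\le y^{1/2}\|\partial_y\Xi_\xi\|_{L^2}$ on the first part:
$$\varepsilon^{1/2}\int_0^\infty\frac{e^{-\zeta}|\Xi_\xi|}y\,dy\lesssim\Lambda_0^{-1/2}\|\varepsilon\partial_y\Xi_\xi\|_{L^2}+\Lambda_0^{1/2}\|e^{-\zeta}\Xi_\xi\|_{L^2}.$$
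Since $e^{-\zeta}\Lambda_0\lesssim\Lambda$, the claim follows. ∎

*Proof of Lemma 3.8.* By Lemma 3.5(d), the residuals contribute $CT^{1/2}\lesssim\gamma^{-1/2}$. All other terms are linear or bilinear in $(w_M,w_L,w_S,\phi)$. The estimates below therefore also prove the Lipschitz bound.

**Linear terms in $f_M$.** We have
$$\mathcal Aw_M-\varepsilon^{-1}\mu^2\phi_x=\varepsilon^{-1}\partial_x\bigl(-\mu^2(\phi-\phi^M)-(1-\kappa_1)\mu^2\phi^M+\kappa_1m_0^2\phi^M\bigr).$$
Each term in parentheses supplies a factor $\varepsilon$:

- the first by (3.13) and $\varrho_M\mu^2\lesssim e^{-y}$;
- the second because $1-\kappa_1\le\varepsilon y$;
- the third because $\|\varrho_Mm_0^2\|_{L^2}\le\|m_0\|_{L^2}\lesssim\varepsilon$.

The third term is supported in $\{\varepsilon y\le2\}$, and the first two decay exponentially. Thus (7.2) gives the bound $C\gamma^{-1}N$. The same holds for $\varepsilon(p_xn\phi_y-pn'\phi_x)$, by (4.2). The $F'$ norms are at most $C\gamma^{-1/2}N$, because $\|\partial_x^jF\|_{F'}\lesssim\gamma^{-1/2}[\varrho_MF]_2$.

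**Linear terms in $f_L$.** Write $\widetilde W_y\phi_x=(\zeta\widetilde W_\zeta)(\phi_x/y)$. Since the weights are nonincreasing in $y$, we have $[\phi/y]_\infty\le[\phi_y]_\infty$. Lemma 3.5(c) and (7.2) then bound the terms containing $\widetilde W$ by $C\gamma^{-1}N$.

Because $w_S$ solves the flat heat equation,
$$\mathcal Lw_S=\partial_x\bigl(\varepsilon^{-1}J^{-1}\Phi^a_y\,w_S\bigr)-\varepsilon\nabla\cdot\bigl((K-I)\varepsilon\nabla w_S+dw_S\bigr).$$
Recall that $K=I$ for $\zeta\le1$ and that $d=O(\zeta)$. By (3.14) and (7.1), the second term contributes $C\gamma^{-1/2}N$.

The coefficient in the first term is $O(\zeta^{1/2}+\zeta)$, and $(\zeta^{1/2}+\zeta)e^{-\Lambda_0\zeta/8}\lesssim\Lambda_0^{-1/2}$. By (3.14) and (7.3), this term is bounded by
$$C\|\langle\xi\rangle\Lambda_0^{-1}b^*\|_{L^2_t\ell^2_\xi}\lesssim\gamma^{-1}N.$$

**Nonlinear terms in $f_M$.** Put $\hat w=w_M/J$. Since $1-\kappa_1\le\varepsilon(1+y)$, estimates (7.1), (2.3) and (3.12) give
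$$\|\mathcal N(\phi,(1-\kappa_1)w_M)\|_{X^*(\varrho_M)}\lesssim\gamma^{-1/2}[(1+y)\nabla\phi]_\infty[\varrho_M\hat w]_2\lesssim\gamma^{-1/2}N^2.$$
This covers the whole non-analytic region. The term $\mathcal N(\phi,(1-\kappa_2)w_L)$ is treated in the same way, using $\varrho_M\lesssim\varepsilon^2\varrho_L$ on its support.

There remains
$$\mathcal N(\phi,\kappa_1w_M)=\varepsilon\partial_x(\kappa_1\hat w\phi_y)-\varepsilon\partial_y(\kappa_1\hat w\phi_x).$$
The first part is covered by (7.2). In the second, let $\eta$ be the frequency of $\phi$. The interactions with $|\eta|\le|\xi-\eta|$ are bounded, through (7.1), by
$$C|\phi_x|_\infty\|\varrho_ME\hat w\|_{2,2}\lesssim\gamma^{-1/2}N^2.$$
For $|\eta|>|\xi-\eta|$ we expand the derivative as $\phi_x\,\varepsilon\partial_y(\kappa_1\hat w)+\varepsilon\kappa_1\hat w\phi_{xy}$, and use
$$|\eta|\,\langle\xi\rangle^5\Lambda_0(\xi)^{-1}\lesssim\gamma^{-1}\langle\eta\rangle^5\Lambda_0(\eta).$$
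These interactions are thus bounded by
$$C\gamma^{-1}\bigl([\phi]_\infty+[\phi_y]_\infty\bigr)\bigl(|\varrho_M\varepsilon\partial_y(\kappa_1\hat w)|_2+|\varrho_M\hat w|_2\bigr)\lesssim\gamma^{-1}N^2.$$
The last step is the reason for including $X'$ in the norm.

For the $F'$ norm, write $\mathcal N(\phi,w)=\varepsilon\phi_y(w/J)_x-\varepsilon\phi_x(w/J)_y$. Then
$$\|\mathcal N(\phi,w)\|_{F'}\lesssim\bigl([\phi]_\infty+[\phi_y]_\infty\bigr)\bigl(\|\varrho_MEw\|_{2,2}+\|\varepsilon w_y\|_{F'}\bigr).$$
The last factor is at most $C(\gamma^{-1/2}+T^{1/2})N$ for $w=w_M$, and at most $C\varepsilon^2N$ for $w=(1-\kappa_2)w_L$.

**Nonlinear terms in $f_L$.** The term $\varepsilon\partial_x(\kappa_2J^{-1}w_L\phi_y)$ is covered by (7.2). For $\varepsilon\partial_y(\kappa_2J^{-1}w_L\phi_x)$, use (7.1), the second inequality in (2.3), and the second bound in (3.13). Both terms contribute at most $C\gamma^{-1/2}N^2$.

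By (3.14), $[e^{4\zeta}yw_S]_\infty\lesssim N$. Since $\varepsilon|\xi|\Lambda_0^{-1/2}\le\gamma^{-1/2}\Lambda_0$, estimate (7.3) gives
$$\|\varepsilon\partial_x(J^{-1}w_S\phi_y)\|_{X^*(\varrho_L)}\lesssim\gamma^{-1/2}[e^{3\zeta}yw_S\phi_y]_\infty\lesssim\gamma^{-1/2}N^2.$$

The last term is $\varepsilon\partial_y(J^{-1}w_S\phi_x)$. Write
$$\varrho_Lw_S\phi_x=H\cdot e^{2\zeta}yw_S,\qquad H=\varepsilon^{1/2}e^{-\zeta}\phi_x/y.$$
Clearly $|H|_2\lesssim N$. We also have
$$E\Lambda|\phi_\xi|\le\min\{y,\alpha^{-1}\}\,\|E\Lambda\nabla\phi_\xi\|_{L^\infty},\qquad\varepsilon^{1/2}|\xi|\,\|\min\{1,(\alpha y)^{-1}\}\|_{L^2_y}\lesssim|\xi|^{1/2}.$$
With $e^{-\zeta}\Lambda_0\lesssim\Lambda$, these give $\|EH\|_{2,2}\lesssim\gamma^{-1/2}N$. Now (7.1) and (2.3) bound the term by $C\gamma^{-1/2}N^2$. ∎

## Appendix A. Construction of admissible solutions

The splitting below, the frequency-dependent lift and the use of two regularity levels follow Iyer and Vicol [14]. Their theorem does not give the normal analyticity in (2.2), which we obtain by a parameter argument in the spirit of [1].

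*Proof of Theorem 3.2.* System (1.3) is equivalent to
$$A_t+\partial_x|\partial_x|A=F_1,\qquad q_t+Zq_x-q_{ZZ}=F_2,\qquad q|_{Z=0}=-A,\tag{A.1}$$
where $v=-ZA_x-\int_0^Zq_x$ and
$$F_1=\partial_x\Bigl(\int_0^\infty q-\tfrac12A^2\Bigr),\qquad F_2=-\partial_x\bigl(Aq+\tfrac12q^2\bigr)-\int_Z^\infty q_x-vq_Z.$$

Let $\vartheta\in\mathbb C$ with $|\vartheta|<1/10$. In this appendix, $\zeta\ge0$ parametrizes the curve $Z=\zeta+\vartheta\varpi(\zeta)$. We read (A.1) with $\partial_Z=j^{-1}\partial_\zeta$ and $dZ=j\,d\zeta$, where $j=1+\vartheta\varpi'$. Then $\operatorname{Re}j^{-2}\ge1/2$ and $|\operatorname{Im}Z|\le\ell$. The initial data are
$$W_0^\vartheta=\sum_k\frac{\vartheta^k}{k!}\varpi^k\partial^kW_0,\qquad q|_{t=0}=-\int_\zeta^\infty W_0^\vartheta\,j\,d\zeta'.$$
The integral $\int_0^\infty W_0^\vartheta j\,d\zeta$ equals $A_0$ for real $\vartheta$, and hence for all $\vartheta$. So the boundary condition holds at $t=0$.

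Let $\gamma$ be a new large constant, and work on $0\le t\le\sigma/(2\gamma)$. Put
$$\mathsf e=e^{(3\sigma-\gamma t)|\xi|},\qquad\rho=e^{(1-\gamma t)\zeta^2},\qquad\Gamma=\gamma^{1/2}(\langle\xi\rangle^{1/2}+\zeta).$$
Define
$$\mathsf n_\xi(f)=\sup_t\|\mathsf e\rho f_\xi\|_{L^2}+\|\Gamma\mathsf e\rho f_\xi\|_{L^2_{t,\zeta}}+\|\mathsf e\rho\,\partial_\zeta f_\xi\|_{L^2_{t,\zeta}},$$
$$\mathsf n_\xi(A)=\sup_t|\mathsf eA_\xi|+\gamma^{1/2}\|\langle\xi\rangle^{1/2}\mathsf eA_\xi\|_{L^2_t},$$
$$\mathsf N=\sum_\xi\Bigl(\langle\xi\rangle^2\bigl(\mathsf n_\xi(A)+\mathsf n_\xi(q)\bigr)+\mathsf n_\xi\bigl((1+\zeta)q_\zeta\bigr)\Bigr).$$

**The linear problem.** For given $F_1,F_2$, we claim that, uniformly in $\vartheta$ and large $\gamma$,
$$\mathsf N\lesssim1+\sum_\xi\Bigl(\|\langle\xi\rangle^{3/2}\mathsf eF_{1,\xi}\|_{L^2_t}+\langle\xi\rangle^2\|\Gamma^{-1}\mathsf e\rho F_{2,\xi}\|_{L^2_{t,\zeta}}+\|(1+\zeta)\mathsf e\rho F_{2,\xi}\|_{L^2_{t,\zeta}}\Bigr).\tag{A.2}$$
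The bound for $A$ is immediate, since $i\xi|\xi|$ is imaginary.

Subtract from $q_\xi$ the lift $l=-A_\xi\kappa(\langle\xi\rangle\zeta)$. It satisfies
$$\|\zeta l_t\|_{L^2}+\|l_\zeta\|_{L^2}+\|\xi Zl\|_{L^2}\lesssim\langle\xi\rangle^{1/2}|A_\xi|+\langle\xi\rangle^{-3/2}|F_{1,\xi}|.$$
Pair the equation for $\mathring q=q_\xi-l$ with $\mathsf e^2\rho^2\mathring q$, and treat $l_t$ by Hardy's inequality. The errors from $\operatorname{Im}Z$ and from derivatives of $\rho$ and $j$ are at most
$$C\|(\langle\xi\rangle^{1/2}+\zeta)\mathsf e\rho\mathring q\|_{L^2}^2$$
plus a fraction of the dissipation. For large $\gamma$ they are absorbed by the decrease of $\mathsf e\rho$. This bounds $\mathsf n_\xi(q)$.

Next pair the equation with $-\partial_\zeta\bigl((1+\zeta)^2\mathsf e^2\rho^2\mathring q_\zeta\bigr)$. Now we use
$$\|l_t\|_{L^2}+\|l_{\zeta\zeta}\|_{L^2}\lesssim\langle\xi\rangle^{3/2}|A_\xi|+|F_{1,\xi}|.$$
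The only new term is the commutator $i\xi j\mathring q$. Its norm in $L^2_{t,\zeta}$, with weight $(1+\zeta)\mathsf e\rho$, is at most $C\langle\xi\rangle\mathsf n_\xi(\mathring q)$. This proves (A.2).

**The nonlinear problem.** For $F_1,F_2$ as defined above, the sum in (A.2) is at most $C\gamma^{-1/2}(\mathsf N+\mathsf N^2)$. To see this, use
$$\sup_{t,\zeta}|\mathsf eq_\xi|\lesssim\mathsf n_\xi((1+\zeta)q_\zeta),\qquad|v_\xi|\lesssim(1+\zeta)|\xi|\bigl(|A_\xi|+\|\rho q_\xi\|_{L^2}\bigr).$$
We also use that $\int_\zeta^\infty$ is bounded on $L^2$ with the weight $\rho$ or $(1+\zeta)\rho$.

- In the first two norms in (A.2), all terms except $vq_Z$ require $5/2$ derivatives of the higher-frequency factor. These lie in $L^2_t$ with norm $C\gamma^{-1/2}\mathsf N$. The other factor is bounded in time.
- The same applies to $vq_Z$ when $v$ has the higher frequency, because $(1+\zeta)\mathsf e\rho q_\zeta$ is bounded in $L^\infty_tL^2$. When $q_Z$ has the higher frequency, use $(1+\zeta)\Gamma^{-1}\le\gamma^{-1/2}$.
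- In the third norm, the functions $(1+\zeta)\mathsf e\rho\langle\xi\rangle q$ and $(1+\zeta)^2\mathsf e\rho q_\zeta$ lie in $\ell^1_\xi L^2_{t,\zeta}$ with norm $C\gamma^{-1/2}\mathsf N$. The other factors are again bounded in time.

Differences obey the corresponding bounds. For large $\gamma$, Picard iteration therefore converges, uniformly in $\vartheta$.

**Normal analyticity.** Each iterate is holomorphic in $\vartheta$, and hence so is $W^\vartheta=j^{-1}q_\zeta$. For real $\vartheta$, uniqueness for the linear problem shows that the iterates are those for $\vartheta=0$, written in another coordinate. Thus
$$W^\vartheta(t,x,\zeta)=W(t,x,\zeta+\vartheta\varpi(\zeta)).$$
The Taylor coefficients at $\vartheta=0$ are $\varpi^k\partial_Z^kW/k!$, so Cauchy's estimates give the first bound in (2.2). Finally, (A.1) bounds $\sum_\xi e^{2\sigma|\xi|}\sup_t|\partial_tA_\xi|$. The second bound in (2.2) follows after shortening the time interval. ∎
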